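# Brown measure convergence for polynomials in Haar unitary and deterministic matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the eigenvalue distribution of every \*-polynomial in independent unitarily invariant normal matrices and bi-unitarily invariant matrices converges almost surely to the Brown measure of its free limit. The input spectra need only be bounded and weakly convergent. For polynomials in Haar unitaries and arbitrary deterministic matrices, we show that such convergence holds if and only if it holds for one deterministic substitution for the unitaries. We also prove it for $A+UBU^*$ and $AUBU^*$, for arbitrary non-normal $A,B$ with non-scalar limits. The proofs use neither least singular value bounds nor local laws.

## 1. Introduction

Petz and Réffy [PR] derived the limiting eigenvalue distribution of a truncated Haar unitary $QUQ$ from an explicit joint density. They observed that it is the Brown measure of the free operator $quq$, and proposed studying this relation. The general question is when the eigenvalues of a model built from Haar unitaries follow the Brown measure of its limit. Convergence of \*-moments is not enough: a nilpotent Jordan block converges in \*-moments to a Haar unitary.

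### Setting

Let $A=(A_j)$ be a finite tuple of deterministic $N\times N$ matrices. We assume that it is *bounded*, meaning uniformly in $N$ in operator norm, and that it converges in \*-distribution to a tuple $a$ in a tracial von Neumann algebra. We usually suppress $N$.

Let $U=(U_1,\dots,U_d)$ be independent Haar unitary matrices, coupled arbitrarily for different $N$. Let $u$ be a tuple of free Haar unitaries, free from $a$. By Voiculescu's theorem, $(A,U)\to(a,u)$ almost surely in \*-distribution ([Vo], [AGZ, §5.4]).

A *polynomial* $P(A,X)$ is a fixed $p\times p$ matrix whose entries are noncommutative polynomials in $A_j,A_j^*,X_i,X_i^{-1}$. We write $\mu_Y$ for the empirical eigenvalue distribution of a matrix $Y$. If $y$ is a limit of $pN\times pN$ matrices, let $\nu_y$ be $p$ times the spectral distribution of $|y|$, and put
$$\ell(y)=\int\log s\,d\nu_y(s)\in[-\infty,\infty).$$
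This is $p$ times the logarithm of the Fuglede–Kadison determinant. The Brown measure $\mu_y$ is characterized by $\ell(y-z)=p\int\log|z-w|\,d\mu_y(w)$ [Br]. In particular, $\ell(y-z)$ is finite for almost every $z$.

Call a bounded sequence $Y$ **stable** if it converges in \*-distribution to some $y$ and $\mu_Y\to\mu_y$ weakly.

### Previous results

For Haar unitaries, stability was known for particular models:

- the single ring theorem (Guionnet–Krishnapur–Zeitouni [GKZ], with hypotheses removed by Rudelson–Vershynin [RV] and Ho–Zhong [HZ]);
- sums of Haar unitaries [BD], non-Hermitian sums of two projections [Zh], and matrix random walks [DHH+];
- $A+U_1\Sigma U_2$, when $A$ is Hermitian or unitary, or under quantitative assumptions on small singular values [HZ].

For general polynomials, the known results need independent entries. Cook–Guionnet–Husson [CGH] treated quadratic polynomials in Ginibre matrices, and Han [H1] treated all degrees. Collins–Kitagawa–Miyagawa–Yuan–Zhong [CKMYZ] proved stability for all GUE polynomials, the Gaussian case of a conjecture of Belinschi–Śniady–Speicher [BSS]. Han [H2] extended this, in probability, to Wigner and i.i.d. matrices with bounded densities and $2+\varepsilon$ moments.

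### New results

**Theorem A.** *If the $A_j$ are diagonal, then for every polynomial $P$, almost surely $\mu_{P(A,U)}\to\mu_{P(a,u)}$.*

*In particular, let each $H_i$ be $U_i\Lambda_iU_i^*$ or $U_i\Lambda_iU_i'$, with independent Haar unitaries and bounded diagonal $\Lambda_i$ whose empirical laws converge. Then every \*-polynomial in the $H_i$ is almost surely stable.*

The limiting laws may be atomic or singular, and no rate of convergence is assumed. By conditioning, the $\Lambda_i$ may be random and independent of the unitaries. So Theorem A covers all polynomials in GUE, Ginibre, Wishart, Jacobi, Haar and truncated Haar matrices. It contains the single ring theorem and the weak convergence theorem of [CKMYZ].

For general $A$ some hypothesis is needed, as the Jordan block shows. The following one is necessary and sufficient.

**Theorem B.** *For any $A$ and $P$, the following are equivalent.*

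1. *There are deterministic invertible $V_1,\dots,V_d$, with $V_i^{\pm1}$ bounded, such that $P(A,V)$ is stable.*
2. *Almost surely $\mu_{P(A,U)}\to\mu_{P(a,u)}$.*

The limit of $P(A,V)$ need have nothing to do with $P(a,u)$. For example, one may try $V_i=I$.

**Theorem C.** *Let $A,B$ be bounded deterministic matrices converging separately in \*-distribution to $a,b$. Neither is assumed normal or stable.*

1. *If neither $a$ nor $b$ is a scalar, then $A+UBU^*$ and $AUBU^*$ are almost surely stable. Their limits are the free sum and the free product of $a$ and $b$.*
2. *If $b\ne0$, then $A+U_1BU_2$ is almost surely stable.*

The hypotheses cannot be dropped: take $A$ a Jordan block and $B=0$ or $I$. Part 2 removes the technical assumptions from the deformed single ring theorem of [HZ].

The method also gives determinants at a prescribed spectral parameter.

**Theorem D.** *Almost surely:*

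1. *for a square matrix $P$ over the complex group ring of the free group, $\frac1N\log|\det P(U)|\to\ell(P(u))$;*
2. *for independent GUE matrices $G_i$, free semicirculars $s_i$ and $c_i\in M_n(\mathbb C)$, $\frac1N\log|\det\sum c_i\otimes G_i|\to\ell(\sum c_i\otimes s_i)$.*

Part 2 was conjectured by Mai and Speicher [MS, Conjecture 1]. We obtain no rates of convergence, and we do not treat orthogonal or non-invariant ensembles.

### Method

We regularize the determinant by maximizing it over perturbations of the unitaries of rank at most $\varepsilon N$. Section 3 shows that a *random* perturbation of that rank nearly attains the maximum. Such a perturbation preserves Haar measure. Section 4 shows, deterministically, that the maximum is asymptotically at least the Fuglede–Kadison determinant.

Regularization by noise goes back to Śniady [Sn]. Invariance under small perturbations is exploited, in different ways, in [RV] and [CKMYZ]. Reduction to irreducible coefficient algebras is used in [H1, H2]. Lemma 4.1 is a quantitative form of Amitsur's lemma on locally linearly dependent operators [Am].

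## 2. Preliminaries

Let $s_1(Y)\ge s_2(Y)\ge\cdots$ be the singular values of $Y$, and let $n_\delta(Y)$ count those below $\delta$. Put
$$h_t(Y)=\frac1N\sum_{j\le tN}\log^+s_j(Y)=\frac1N\max_{0\le j\le tN}\log\|{\textstyle\bigwedge^j}Y\|.$$
Then
$$h_t(Y)\le t\log^+\|Y\|,\qquad h_t(YY')\le h_t(Y)+h_t(Y'),\qquad h_t(Y+Y')\le h_t(Y)+h_t(Y')+t\log2. \tag{2.1}$$
For the last inequality, write $Y+Y'=(I\ \ I)\operatorname{diag}(Y,I)\operatorname{diag}(I,Y')(I\ \ I)^*$.

A bounded sequence of square matrices is **regular** if it is eventually invertible and
$$\lim_{t\to0}\limsup_N h_t(Y^{-1})=0.$$
We also use this notion along subsequences. The next lemma is the standard Hermitization step.

**Lemma 2.1.** *Let $Y$ be bounded and converge to $y$ in \*-distribution.*

*(a) We have $\limsup\frac1N\log|\det Y|\le\ell(y)$. If $\frac1N\log|\det Y|\to\ell(y)>-\infty$, then $Y$ is regular.*

*(b) $Y$ is stable if and only if every subsequence has a further subsequence along which $\frac1N\log|\det(Y-z)|\to\ell(y-z)$ for almost every $z$.*

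*Proof.* (a) For $0<\delta<1$ we have $\frac1N\sum\log\max(s_j,\delta)\to\int\log\max(s,\delta)\,d\nu_y$. This gives the first claim. Under the second hypothesis, subtraction gives $\frac1N\sum\log^+(\delta/s_j)\to\int\log^+(\delta/s)\,d\nu_y$. Hence
$$\limsup h_t(Y^{-1})\le t\log(1/\delta)+\int\log^+(\delta/s)\,d\nu_y.$$
Let $t\to0$ and then $\delta\to0$.

(b) For probability measures on a fixed compact set, weak convergence is equivalent to $L^1_{\rm loc}$ convergence of the logarithmic potentials. These potentials are bounded in $L^2_{\rm loc}$, so this is equivalent to local convergence in measure. ∎

Let $e_1,\dots,e_d$ be diagonal projections in $M_k$ with sum $I$. For a $d$-tuple $X$, write $\mathbf X=\sum e_i\otimes X_i$. A **pencil** is a map
$$L(X)=L_0-\Phi\mathbf X\Psi,$$
where $L_0,\Phi,\Psi$ are bounded, of sizes $nN\times nN$, $nN\times kN$ and $kN\times nN$. The integers $n,k$ are fixed.

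**Lemma 2.2 (Higman's linearization).** *For every polynomial $P$ there is a pencil $L(X)=L_0+\sum c_i\otimes X_i$, with the blocks of $L_0$ affine in $A,A^*$, such that:*

- *$|\det L(X)|=|\det P(A,X)|$ for unitary $X$, and $\ell(L(u))=\ell(P(a,u))$;*
- *if $V^{\pm1}$ is bounded, then $L(V)$ is regular if and only if $P(A,V)$ is.*

*Proof.* Suppose $Q=Q_0+b\Omega^{-1}c$, with $b$ a column, $c$ a row and $\Omega\in\{1,X_1,\dots,X_d\}$. Then
$$\begin{pmatrix}Q_0&b\\-c&\Omega\end{pmatrix}=\begin{pmatrix}I&b\Omega^{-1}\\0&1\end{pmatrix}\begin{pmatrix}Q&0\\0&\Omega\end{pmatrix}\begin{pmatrix}I&0\\-\Omega^{-1}c&1\end{pmatrix}.$$
Use this with $\Omega=1$ until all monomials have length at most one. Then use it with $\Omega=X_i$ to remove the inverses. The result is a pencil with $k=nd$. Each step has the stated properties, by (2.1) and the multiplicativity of both determinants. ∎

For a pencil $L$ and a unitary tuple $X$, put $f=\det L$ and
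$$S_r(X)=\max\{|f(XW)|:\ W_i\text{ unitary},\ \operatorname{rank}(W_i-I)\le r\},$$
where $XW=(X_iW_i)_i$.

## 3. A random low-rank perturbation is nearly optimal

For $1\le r\le N/2$, let
$$W_i=Q_i\operatorname{diag}(w_{i1},\dots,w_{ir},1,\dots,1)\,Q_i^*. \tag{3.1}$$
Here the $Q_i$ are Haar unitary, the $w_{ij}$ are uniform on the unit circle $\mathbb T$, and all are independent.

**Proposition 3.1.** *There is $C=C(k,d)$ such that, for every pencil and every unitary tuple $X$,*
$$\mathbb P\Big(|f(XW)|\ge e^{-Cr\log(eN/r)}S_r(X)\Big)\ge1-e^{-r}.$$

*Proof.* Regard $g=f(XW)$ as a function on the compact connected group $(U(N)\times\mathbb T^r)^d$. Its maximum modulus is $S_r(X)$. We may assume $g\not\equiv0$. Then $g\neq0$ almost surely, by real analyticity.

**Step 1: from the maximum to the mean square.** Put $F_i=W_i-I$, so that $g=\det(L(X)-\Phi\mathbf X\mathbf F\Psi)$. By the expansion of the determinant of a sum and Cauchy–Binet, $g$ is a linear combination of minors of $\mathbf F$. (The empty minor is $1$.) Each nonzero minor of $\mathbf F$ is a product of $k$ minors, one from each diagonal block.

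By Cauchy–Binet again, every minor of $F_i$ lies in the span $\mathcal H_i$ of the functions
$$\prod_{j\in S'}w_{ij}\cdot\det Q_i[I,S]\ \overline{\det Q_i[J,S]},\qquad S,S'\subset\{1,\dots,r\},\quad |I|=|J|=|S|.$$
This space is invariant under left translations, and $\dim\mathcal H_i\le4^r\binom Nr^2\le(2eN/r)^{2r}$.

So $g$ lies in a left-invariant space $\mathcal H$ of dimension at most $(2eN/r)^{2kr}$. For an orthonormal basis $(\phi)$ of $\mathcal H$, the function $\sum|\phi|^2$ is invariant, hence equal to $\dim\mathcal H$. Cauchy–Schwarz gives
$$S_r(X)^2\le(2eN/r)^{2kr}\,\mathbb E|g|^2. \tag{3.2}$$

**Step 2: a martingale of polynomials of bounded degree.** The function $g$ depends only on the phases and on the first $r$ columns of each $Q_i$. Reveal these $2dr$ variables one at a time, taking the columns of each $Q_i$ in increasing order. Let $Z_s$ be the conditional expectation of $|g|^2$ after $s$ steps.

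We claim that, given the past, $Z_s$ is a homogeneous polynomial of degree $4k$ evaluated at a uniform point $q$ of a Euclidean unit sphere.

If a phase $w$ is revealed, then $Z_s$ is a trigonometric polynomial of degree at most $k$ in $w$. Write $w=q^2$ with $q$ uniform on $\mathbb T$, and homogenize using powers of $|q|^2$.

Suppose column $j$ of $Q_i$ is revealed. Conditionally, $Q_i=Q^0\operatorname{diag}(I_{j-1},Q')$, where $Q^0$ is fixed and $Q'$ is Haar in $U(N')$, with $N'=N-j+1\ge2$. Then $Z_s$ is a function of the first column $q$ of $Q'$.

Let $\mathcal K$ be the span of products of $2k$ minors of $Q'$ and $2k$ conjugates of minors. It is invariant under left and right translations. It contains $|g|^2$ for each value of the other variables, so it contains the average $Z_s$.

The elements of $\mathcal K$ that depend only on $q$ form a $U(N')$-invariant space of functions on the sphere. Any such finite-dimensional space is a direct sum of spaces $H(\alpha,\beta)$ of spherical harmonics of bidegree $(\alpha,\beta)$ [Ru, §12.3]. Left multiplication by $\operatorname{diag}(e^{i\varphi},1,\dots,1)$ multiplies each minor by $1$ or $e^{i\varphi}$, so it acts on $\mathcal K$ with frequencies in $[-2k,2k]$. Since $H(\alpha,\beta)$ contains $q_1^\alpha\bar q_2^\beta$ and $q_2^\alpha\bar q_1^\beta$, only $\alpha,\beta\le2k$ occur.

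Finally, $g$ is unchanged when a column of $Q_i$ is multiplied by a phase. So only terms with $\alpha=\beta$ occur in $Z_s$. Multiplying them by $|q|^{4k-2\alpha}$ proves the claim.

**Step 3: negative moments.** The Carbery–Wright inequality [CW, Theorem 8] states that a real polynomial $\pi\neq0$ of degree at most $D$ in a Gaussian vector satisfies
$$\mathbb P(|\pi|\le x\,\mathbb E|\pi|)\le CDx^{1/D},$$
with $C$ absolute. Apply it, given the past, to $\pi(\gamma)=|\gamma|^{4k}Z_s(\gamma/|\gamma|)$, with $\gamma$ standard Gaussian. For $\theta=1/(8k)$ it gives $\mathbb E(\pi/\mathbb E\pi)^{-\theta}\le C_k$.

The radius and direction of $\gamma$ are independent, and the radial factor of this expectation is at least $1$ by Jensen's inequality. Therefore
$$\mathbb E\big[(Z_s/Z_{s-1})^{-\theta}\mid\text{past}\big]\le C_k.$$
Iterating gives $\mathbb E(|g|^2/\mathbb E|g|^2)^{-\theta}\le C_k^{2dr}$. By Markov's inequality, $|g|^2\ge e^{-Cr}\mathbb E|g|^2$ with probability at least $1-e^{-r}$. Combine this with (3.2). ∎

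## 4. Repairing a determinant by a low-rank perturbation

This section is deterministic. Fix a nonprincipal ultrafilter on $\mathbb N$. Here all limits in $N$, the symbols $o(\cdot)$, and the words "eventually" and "regular" refer to it.

### 4.1 Slices

Consider sequences $Y$ of matrices of size $O(N)$.

- $Y$ is *tight* if $\lim s_{\lceil cN\rceil}(Y)<\infty$ for every $c>0$.
- $Y$ is *negligible* if all these limits vanish. Equivalently, $Y$ is the sum of a matrix of norm $o(1)$ and a matrix of rank $o(N)$.

We write $Y\equiv Y'$ if $Y-Y'$ is negligible. By Weyl's inequalities, both classes are closed under sums and products, and the product of a tight and a negligible sequence is negligible.

Let $T\in M_k\otimes M_N$ have $N\times N$ blocks $T_{\alpha\beta}$. For $x,y\in\mathbb C^N$, define the *slice*
$$T[y,x]=(y^*T_{\alpha\beta}x)_{\alpha,\beta}\in M_k.$$
If $T$ has rank $\rho$, it is *supported* on a subspace $Z\subset\mathbb C^N$ of dimension at most $2k\rho$. This means that $T$ and $T^*$ vanish on $\mathbb C^k\otimes Z^\perp$.

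The functionals $\phi\in M_k^*$ for which $(\phi\otimes\mathrm{id})T$ is negligible form a linear space. Let $\mathcal V(T)\subset M_k$ be its annihilator. Expanding $T$ in a basis of $M_k$ adapted to $\mathcal V(T)$ shows that $T\equiv T^0$ for some $T^0\in\mathcal V(T)\otimes M_N$.

**Lemma 4.1.** *Let $T$ be tight, $\mathcal V=\mathcal V(T)$, and $T\equiv T^0\in\mathcal V\otimes M_N$. There are $c,C>0$ such that eventually the following holds. For every subspace $Z$ with $\dim Z\le cN$ and every $v\in\mathcal V$ with $\|v\|\le1$, there are $x,y\perp Z$ with $\|x\|,\|y\|\le C$ and $T^0[y,x]=v$.*

*Proof.* We may assume $\mathcal V\ne0$. Give it the Hilbert–Schmidt norm.

For a unit functional $\phi\in\mathcal V^*$, the sequence $T_\phi=(\phi\otimes\mathrm{id})T^0$ is not negligible. So for some $c_\phi>0$ it eventually has at least $4c_\phi N$ singular values that are at least $2c_\phi$. By tightness, there are a constant $R_\phi$ and a subspace $Z_\phi$ of dimension at most $c_\phi N$ such that $\|T^0[y,x]\|\le R_\phi$ for all unit $x\perp Z_\phi$ and unit $y$.

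Suppose $\dim Z\le c_\phi N$. The compression of $T_\phi$ from $(Z+Z_\phi)^\perp$ to $Z^\perp$ differs from $T_\phi$ by rank at most $3c_\phi N$, so its norm is at least $2c_\phi$. Hence there are unit vectors $x,y\perp Z$ with
$$\|T^0[y,x]\|\le R_\phi,\qquad|\psi(T^0[y,x])|\ge c_\phi\quad\text{whenever }\|\psi-\phi\|\le c_\phi/R_\phi.$$
Cover the unit sphere of $\mathcal V^*$ by finitely many such neighborhoods. This gives constants $c',R$ that eventually work for all unit $\psi$ at once.

Take $c=c'/2$. Choose unit pairs $(x_j,y_j)$ successively, for $j\le\dim\mathcal V$. At each step take $\psi$ vanishing on the earlier slices $v_i=T^0[y_i,x_i]$. Require the new vectors to be orthogonal to $Z$ and to all $T^0_{\alpha\beta}x_i$ and $(T^0_{\alpha\beta})^*y_i$ with $i<j$.

Then $T^0[y_i,x_j]=0$ for $i\ne j$. Each $v_j$ has norm at most $R$ and distance at least $c'$ from the span of its predecessors. By Cramer's rule, $v=\sum\lambda_jv_j$ with bounded $\lambda_j$. Take $x=\sum\lambda_jx_j$ and $y=\sum y_j$. ∎

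### 4.2 The repair

**Proposition 4.2.** *Let $L$ be a pencil and $X$ a sequence of unitary tuples. Suppose that $L_X=L(X)$ is eventually invertible and that*
$$\frac1N\sum_j\delta_{s_j(L_X)}\to\nu\ \text{ weakly},\qquad\int\log s\,d\nu>-\infty.$$
*Put $T=\Psi L_X^{-1}\Phi$. Let $\mathcal A\subset M_k$ be the algebra generated by $\mathcal V(T)$ and $e_1,\dots,e_d$. Assume one of the following.*

*(I) $L_V=L(V)$ is regular for some bounded tuple $V$.*

*(II) $\mathcal A=M_k$, $\Phi$ has a bounded right inverse, and $\Psi$ has a bounded left inverse.*

*Then $\lim\frac1N\log S_{\lceil\varepsilon N\rceil}(X)\ge\int\log s\,d\nu$ for every $\varepsilon>0$.*

We first lift the small singular values by a perturbation with coefficients in $\mathcal A$. We then reproduce its effect on the determinant by changing only $X$.

*Proof.* Since $\nu(\{0\})=0$, the sequence $T$ is tight. Let $\mathcal V$ and $T^0$ be as in Lemma 4.1. Choose $\eta_N\to0$, with $0<\eta_N<1/e$, such that $T-T^0$ is a matrix of norm at most $\eta_N$ plus a matrix of rank $o(N)$.

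Let $0<\delta<1/4$. **No constant below depends on $N$ or $\delta$.** For a suitably large constant $C_0\geq 1$, put
$$t=\delta+\nu([0,C_0\delta]).$$
Eventually $n_{C_0\delta}(L_X)\le tN$. Since $\log s$ is $\nu$-integrable,
$$t\log(1/\delta)\to0\qquad(\delta\to0). \tag{4.1}$$

**Step 1: a repair with coefficients in $\mathcal A$.** We construct a tuple $X'$, an orthogonal projection $\Pi$ on $\mathbb C^N$ (identified with $I\otimes\Pi$), and $K\in\mathcal A\otimes M_N$ with the following properties. The matrix
$$\hat L=L(X')-\Phi K\Psi$$
is eventually invertible and, with $\hat T=\Psi\hat L^{-1}\Phi$:

- (a) $K=\Pi K$, and $K$ and all $X_i'-X_i$ have norm at most $C$ and rank at most $CtN$;
- (b) $\eta_N\|\hat T\Pi\|\to0$;
- (c) $\lim h_\sigma(\hat L^{-1})\le C(\sigma\log(1/\delta)+\kappa(\sigma))$ for $\sigma>0$, where $\kappa$ does not depend on $\delta$ and $\kappa(\sigma)\to0$ as $\sigma\to0$.

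For a square matrix $G$, let $H(G)$ be the matrix that, in a singular value decomposition of $G$, adds $1/2$ to each singular value below $\delta$. Thus
$$\operatorname{rank}H(G)=n_\delta(G),\qquad\|H(G)\|\le\tfrac12,\qquad\|(G+H(G))^{-1}\|\le1/\delta.$$

*Case (II).* Take $X'=X$, $\Pi=I$ and $K=-\Phi^+H(L_X)\Psi^+$, where $\Phi^+,\Psi^+$ are the one-sided inverses. Then $\hat L=L_X+H(L_X)$, and (a)–(c) hold with $\kappa=0$.

*Case (I).* Put $Y=X-V$, $M=\Psi L_V^{-1}\Phi$ and $\kappa(\sigma)=\lim h_\sigma(L_V^{-1})$. Regularity makes $M$ tight. For any $J$, the matrix $L_V-\Phi J\Psi$ is invertible exactly when $I-MJ$ is. In that case
$$\begin{aligned}(L_V-\Phi J\Psi)^{-1}&=L_V^{-1}+L_V^{-1}\Phi J(I-MJ)^{-1}\Psi L_V^{-1},\\ \Psi(L_V-\Phi J\Psi)^{-1}\Phi&=(I-MJ)^{-1}M.\end{aligned} \tag{4.2}$$
Taking $J=\mathbf Y$ gives
$$(I-M\mathbf Y)^{-1}=I+T\mathbf Y,\qquad(I+T\mathbf Y)M=T. \tag{4.3}$$

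*We first show that $M\equiv M^0$ for some $M^0\in\mathcal A\otimes M_N$.* Add a scalar $o(1)$ to $I+T^0\mathbf Y$ to obtain an invertible $D\in\mathcal A\otimes M_N$. Its inverse lies in the same finite-dimensional unital algebra. By (4.3), $D(I-M\mathbf Y)\equiv I$, so $D^{-1}$ is tight. Also $DM\equiv T^0$. Hence we may take $M^0=D^{-1}T^0$.

*Next we remove the exceptional directions.* Enlarge $\eta_N$ so that $M-M^0$ is also a matrix of norm at most $\eta_N$ plus one of rank $o(N)$. Put $R_N=\log(1/\eta_N)$. Since $M^0$ is tight, only $o(N)$ of its singular values exceed $R_N$. So there is a projection $\Pi$ of corank $o(N)$ with
$$\|(M-M^0)\Pi\|\le\eta_N,\qquad\|M^0\Pi\|\le R_N. \tag{4.4}$$
Let $G=I-M^0\Pi\mathbf Y\in\mathcal A\otimes M_N$. Then $G\equiv I-M\mathbf Y$. By (4.3), $s_j((I-M\mathbf Y)^{-1})\le1+Cs_j(L_X^{-1})$. Hence, if $C_0$ is large enough, eventually
$$n_\delta(G)\le n_{2\delta}(I-M\mathbf Y)+o(N)\le n_{C_0\delta}(L_X)+o(N)\le2tN.$$

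*Now we repair the irreducible blocks.* In an orthonormal basis adapted to a composition series of $\mathbb C^k$, the algebra $\mathcal A$ is block upper triangular. The diagonal blocks are irreducible representations $\pi_j$. Let $G_j,M_j,Y_j$ be the images of $G,M^0\Pi,\mathbf Y$ under $\pi_j\otimes\mathrm{id}$, so that $G_j=I-M_jY_j$.

We have $n_\delta(G_j)\le n_\delta(G)$. Indeed, if $G$ is invertible then $G_j^{-1}$ is a compression of $G^{-1}$. The resulting singular value inequalities extend to singular $G$ by continuity.

Put $H_j=H(G_j)$ and $K_j=Y_j((I+H_j)^{-1}-I)$. Then $\|K_j\|\le C$ and $\operatorname{rank}K_j\le2tN$. Moreover
$$I-M_j(Y_j+K_j)=(G_j+H_j)(I+H_j)^{-1},$$
and this matrix has an inverse of norm at most $3/(2\delta)$.

Choose one $\pi_j$ from each equivalence class. By the Burnside–Wedderburn density theorem, their direct sum maps $\mathcal A$ onto the direct sum of the corresponding full matrix algebras. A fixed linear right inverse of this map lifts the chosen $K_j$ to some $K^0\in\mathcal A\otimes M_N$, with $\|K^0\|\le C$ and $\operatorname{rank}K^0\le CtN$. Define
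$$X'=V+\Pi Y,\qquad K=\Pi K^0,\qquad J=\Pi(\mathbf Y+K^0).$$
Then (a) holds, and $\hat L=L_V-\Phi J\Psi$.

*It remains to check (b) and (c).* Write $I-M^0J=\Delta+\Gamma$, with $\Delta$ block diagonal and $\Gamma$ strictly block upper triangular. Equivalent representations are conjugate by fixed matrices, so $\|\Delta^{-1}\|\le C/\delta$. We have
$$(I-M^0J)^{-1}=\sum_{j<k}(-\Delta^{-1}\Gamma)^j\Delta^{-1},$$
and $\Gamma$ is a sum of at most $k^2$ blocks of $-M^0J$. So (2.1) and (4.4) give
$$\|(I-M^0J)^{-1}\|\le(CR_N/\delta)^k,\qquad h_\sigma((I-M^0J)^{-1})\le C\big(\sigma\log(1/\delta)+h_\sigma(M)\big).$$
Now $\|(M-M^0)J\|\le C\eta_N$, and $\eta_NR_N^j\to0$ for every $j$. By a Neumann series, $I-MJ$ is eventually invertible and its inverse obeys the same two bounds with a larger $C$. The first identity in (4.2), together with (2.1), gives (c). The second gives $\|\hat T\Pi\|\le(CR_N/\delta)^{k+1}$, and hence (b).

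**Step 2: the determinant of $\hat L$.** Let $\rho=\lceil CtN\rceil$ be at least $\operatorname{rank}(\hat L-L_X)$ and at least $n_\delta(L_X)$. Take $\delta$ small enough that $2\rho<nN$. Since $s_j(\hat L)\ge s_{j+\rho}(L_X)$,
$$\begin{aligned}\log|\det\hat L|&\ge\sum_{\rho<j\le nN-\rho}\log s_j(L_X)-Nh_{2\rho/N}(\hat L^{-1})\\&\ge\sum_{j\le nN}\log\max(s_j(L_X),\delta)-2\rho\log^+\|L_X\|-Nh_{2\rho/N}(\hat L^{-1}).\end{aligned}$$
By (c),
$$\lim\frac1N\log|\det\hat L|\ge\int\log s\,d\nu-C\big(t\log(1/\delta)+\kappa(Ct)\big). \tag{4.5}$$

**Step 3: simulating $K$ by a change of $X'$.** For all small $\delta$, we find a tuple $E$ with $\|E_i\|\le C$ and $\operatorname{rank}E_i\le CtN$ such that
$$|f(X'+E)|=e^{o(N)}|\det\hat L|. \tag{4.6}$$

Fix a basis of $\mathcal A$ consisting of words
$$w=e_{i_0}v_1e_{i_1}\cdots v_le_{i_l},\qquad l\ge0,\quad v_j\in\mathcal V,\quad\|v_j\|\le1.$$
Write $K=\sum_ww\otimes K_w$. By (a) and the singular value decomposition, $K_w=\sum_m\xi_{wm}\zeta_{wm}^*$ with at most $CtN$ terms. For fixed $w$, the $\zeta_{wm}$ are orthonormal. The $\xi_{wm}$ are orthogonal, have norm at most $C$, and lie in the range of $\Pi$.

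We have $\operatorname{rank}(\hat T-T)\le\operatorname{rank}(\hat L-L_X)$. So $\hat T-T^0$ is a matrix of norm at most $\eta_N$ plus a matrix supported on a subspace $Z_0$ with $\dim Z_0\le CtN$.

For each triple $(w,m,j)$ with $1\le j\le l$, in turn, use Lemma 4.1 to choose bounded vectors $x_{wmj},y_{wmj}$ with $T^0[y_{wmj},x_{wmj}]=v_j$. Require both to be orthogonal to:

- the subspace $Z_0$;
- all vectors $\hat T_{\alpha\beta}\xi$ and $(\hat T_{\alpha\beta})^*\zeta$;
- all earlier $x$ and $y$, and the corresponding $\hat T_{\alpha\beta}x$ and $(\hat T_{\alpha\beta})^*y$.

These conditions exclude at most $CtN$ dimensions, so the lemma applies once $\delta$ is small.

The slice $\hat v_{wmj}=\hat T[y_{wmj},x_{wmj}]$ is within $C\eta_N$ of $v_j$. All slices $\hat T[y,\xi]$ and $\hat T[\zeta,x]$ vanish, and so does $\hat T[y,x]$ when $x$ and $y$ belong to different triples.

With the conventions $x_{wm0}=\xi_{wm}$ and $y_{wm,l+1}=\zeta_{wm}$, set
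$$\mathbf E=\sum_{w,m}\ \sum_{j=0}^{l}e_{i_j}\otimes x_{wmj}\,y_{wm,j+1}^*.$$
This has the required form $\sum e_i\otimes E_i$ and has rank at most $CtN$. For fixed $(w,j)$, the sum over $m$ involves two bounded orthogonal families. Hence $\|\mathbf E\|\le C$.

By Sylvester's determinant identity,
$$f(X'+E)=\det\hat L\cdot\det(I-\hat T(\mathbf E-K)).$$
Let $\Xi$ be the matrix whose columns are the $\xi$'s followed by the new $x$'s. Let $\Theta$ consist of the $\zeta$'s followed by the new $y$'s, in the same order. With respect to this splitting,
$$\mathbf E-K=(I\otimes\Xi)\begin{pmatrix}F_{00}&F_{01}\\F_{10}&F_{11}\end{pmatrix}(I\otimes\Theta)^*,\qquad(I\otimes\Theta)^*\hat T(I\otimes\Xi)=\begin{pmatrix}\Sigma_0&0\\0&\Sigma_1\end{pmatrix},$$
where $\Sigma_1=\operatorname{diag}(\hat v_{wmj})$.

The matrix $F$ is read off from the definitions. For each $(w,m)$ with $l\ge1$, it has the diagonal entry $-w$ in $F_{00}$, and the entries $e_{i_0},\dots,e_{i_l}$ along the path
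$$(w,m)\to(w,m,1)\to\cdots\to(w,m,l)\to(w,m).$$
Words with $l=0$ contribute nothing. So $\Sigma_1F_{11}$ is nilpotent, and
$$F_{00}+F_{01}(I-\Sigma_1F_{11})^{-1}\Sigma_1F_{10}=\operatorname{diag}(\hat w_m-w),$$
where $\hat w_m=e_{i_0}\hat v_{wm1}e_{i_1}\cdots\hat v_{wml}e_{i_l}$.

Apply Sylvester's identity, take the Schur complement of $I-\Sigma_1F_{11}$ (which has determinant $1$), and apply Sylvester's identity again. This gives
$$\det(I-\hat T(\mathbf E-K))=\det(I-\hat TK'),\qquad K'=\sum_{w,m}(\hat w_m-w)\otimes\xi_{wm}\zeta_{wm}^*.$$
Here $K'=\Pi K'$, and $\|K'\|\le C\eta_N$ by orthogonality. By (b), $\|\hat TK'\|\to0$. This proves (4.6).

**Step 4: returning to unitaries.** Write $X_i'+E_i=X_i(I+F_i)$, where $\|F_i\|\le C$ and $\operatorname{rank}F_i\le CtN$. The subspace $\operatorname{ran}F_i+\operatorname{ran}F_i^*$ reduces $I+F_i$, which is the identity on its complement.

Take a singular value decomposition of $I+F_i$ on this subspace, and treat the singular values as complex variables $\lambda$. There are at most $CtN$ of them in total, and $f$ has degree at most $k$ in each. When all $|\lambda|=1$, the matrices $I+F_i$ become unitary and still differ from $I$ by rank at most $CtN$.

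A polynomial $\pi$ of degree at most $k$ satisfies $|\pi(\lambda)|\le\max(1,|\lambda|)^k\max_{\mathbb T}|\pi|$. Apply this in each variable. For $\delta$ small in terms of $\varepsilon$, we obtain
$$|f(X'+E)|\le e^{CtN}S_{\lceil\varepsilon N\rceil}(X).$$
Combine this with (4.5) and (4.6), and let $\delta\to0$ using (4.1). ∎

## 5. Proofs of the theorems

### 5.1 Combining the two propositions

For $\varepsilon=\frac13,\frac14,\dots$ and large $N$, take $W^\varepsilon$ as in (3.1) with $r=\lceil\varepsilon N\rceil$, independent of $U$. Put $X^\varepsilon=U(W^\varepsilon)^{-1}$. Then $X^\varepsilon$ is a Haar tuple independent of $W^\varepsilon$, and $U=X^\varepsilon W^\varepsilon$.

Fix $P$. On unitary tuples, $|f|=|\det P(A,\cdot)|$ and $S_r$ do not depend on the choice of linearization. Let $\Omega_P$ be the event that, for every $\varepsilon$:

1. $(A,U)$ and $(A,X^\varepsilon)$ converge to $(a,u)$ in \*-distribution;
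2. $P(A,X^\varepsilon)$ is invertible for every $N$ such that $\det P(A,\cdot)$ is not identically zero;
3. for all large $N$,
$$\tfrac1N\log|\det P(A,U)|\ge\tfrac1N\log S_{\lceil\varepsilon N\rceil}(X^\varepsilon)-C\varepsilon\log(e/\varepsilon).$$

This event has probability one. Item 1 is asymptotic freeness. Item 2 holds because $U(N)^d$ is connected and Zariski dense in $M_N^d$. Item 3 follows from Proposition 3.1, applied conditionally on $X^\varepsilon$, and Borel–Cantelli.

The size of the linearization of $P-z$ does not depend on $z$. By Fubini's theorem,
$$\text{almost surely, }\Omega_{P-z}\text{ holds for almost every }z. \tag{5.1}$$

**Proposition 5.1.** *On $\Omega_P$ the following holds. If $V^{\pm1}$ is bounded and $P(A,V)$ is regular along a subsequence, then along that subsequence*
$$\tfrac1N\log|\det P(A,U)|\to\ell(P(a,u)).$$

*Proof.* Lemma 2.1(a) gives the upper bound, so we may assume $\ell(P(a,u))>-\infty$. Take any nonprincipal ultrafilter containing the subsequence. By Lemma 2.2 and items 1 and 2, Proposition 4.2(I) applies to each $X^\varepsilon$. By item 3, the limit along the ultrafilter is at least $\ell(P(a,u))-C\varepsilon\log(e/\varepsilon)$. Both $\varepsilon$ and the ultrafilter are arbitrary. ∎

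### 5.2 Proof of Theorem B

For (2)⇒(1), let $V$ be a typical realization of $U$.

Assume (1), and fix a realization as in (5.1). By Lemma 2.1, every subsequence has a further subsequence along which $P(A,V)-z$ is regular for almost every $z$. Along it, Proposition 5.1 gives
$$\tfrac1N\log|\det(P(A,U)-z)|\to\ell(P(a,u)-z)$$
for almost every $z$. Lemma 2.1(b) now gives (2). ∎

### 5.3 Proof of Theorem A

Let $\theta_N\to\theta$ be the joint empirical law of the diagonal entries of the $A_j$. The matrix $P(A,I)$ is a direct sum of $p\times p$ matrices $P(x,1)$. Their eigenvalues depend continuously on $x$, so
$$\mu_{P(A,I)}=\int\mu_{P(x,1)}\,d\theta_N(x)\to\int\mu_{P(x,1)}\,d\theta(x).$$
The limit is $\mu_{P(a,1)}$, because $\ell(P(a,1)-z)=\int\log|\det(P(x,1)-z)|\,d\theta(x)$. So Theorem B applies with $V=I$.

For the second statement, reorder the entries of each $\Lambda_i$ so that their joint empirical law converges. Typical independent permutations achieve this. The permutations are absorbed by the Haar unitaries. ∎

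### 5.4 Proof of Theorem C

Replacing $B$ by a typical unitary conjugate, we may assume that $(A,B)$ converges jointly.

**Part 2.** Since $b\ne0$, there is $c>0$ such that $B$ has at least $cN$ singular values that are at least $c$, for all large $N$. For almost every $z$, the operator $a-z$ is injective. Then $n_\delta(A-z)\le cN$ for some $\delta>0$ and all large $N$.

Choose unitaries $V_1,V_2$ so that $V_1BV_2$ has the same singular vectors as $A-z$, with the singular values in the opposite order. All singular values of $A-z+V_1BV_2$ are then at least $\min(c,\delta)$, so this sequence is regular. Apply Proposition 5.1, (5.1) and Lemma 2.1(b).

**Part 1.** Let $P$ be $A+B'$ or $AB'$, where $B'=XBX^{-1}$. Then $L(X)=(P-z)X$ is a pencil with $d=1$, $k=2$, $L_0=0$,
$$\Psi=\begin{pmatrix}I\\B\end{pmatrix},\qquad\Phi=-(A-z\ \ \ I)\quad\text{or}\quad\Phi=(zI\ \ -A),$$
respectively. For $z\ne0$, the bounded one-sided inverses in (II) exist.

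An operator in a tracial von Neumann algebra has at most countably many eigenvalues, since its eigenspaces are independent and have total trace at most one. So almost every $z$ has the following properties:

- $z\ne0$ and $\ell(P(a,b,u)-z)>-\infty$;
- $a+\lambda-z$ and $\lambda a-z$ are injective for every eigenvalue $\lambda$ of $b$;
- $z$ is not an eigenvalue of $A+B$ or $AB$ for any $N$.

Fix such a $z$, work on $\Omega_{P-z}$, and let $X=X^\varepsilon$. We show that $\mathcal A=M_2$ for every ultrafilter. The proof of Proposition 5.1, with (II) in place of (I), and Lemma 2.1(b) then give the result.

Put $G=(P-z)^{-1}$, which is tight. We use a cancellation rule: if $Q$ is bounded with an injective limit, $Y$ is tight and $QY\equiv0$, then $Y\equiv0$. This holds because an $o(1)$ perturbation of $Q$ has a tight inverse.

Suppose $\mathcal A\ne M_2$. By Burnside's theorem, $\mathcal A$ has an invariant line. So $\beta^*\mathcal V(T)\alpha=0$ for some nonzero $\alpha,\beta\in\mathbb C^2$. Since $T=\Psi X^{-1}G\Phi$, this says
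$$B_1GA_1\equiv0,$$
where $A_1$ is a nontrivial linear combination of $I,A$ and $B_1$ is one of $I,B'$. Their limits $a_1,b_1$ are nonzero, because $a,b$ are not scalars.

If $b_1$ were injective, cancellation would give $GA_1\equiv0$ and hence $A_1\equiv0$, which is false. So after scaling, $B_1=B'-\lambda$ for an eigenvalue $\lambda$ of $b$.

Let $Q=A+\lambda-z$ for the sum and $Q=\lambda A-z$ for the product. Then $P-z-Q$ equals $B_1$ or $AB_1$, so $QGA_1\equiv A_1$. Since $Q$ commutes with $A_1$, we get $Q(GA_1Q-A_1)\equiv0$. Cancellation gives $A_1\equiv GA_1Q$. Therefore
$$B_1A_1\equiv B_1GA_1Q\equiv0.$$
But freeness gives $\|b_1a_1\|_2=\|b_1\|_2\|a_1\|_2>0$, a contradiction. ∎

### 5.5 Proof of Theorem D

By Lemma 2.1(a), we may assume that the proposed limit is finite. The limiting operator is then injective. In part 1, linearize it as $c_0\otimes1+\sum c_i\otimes u_i$, with $c_i\in M_n$.

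In both parts, comparison of von Neumann dimensions shows that no subspace $S\subset\mathbb C^n$ has $\dim\sum_ic_iS<\dim S$. Equivalently, $(c_i)$ lies outside the null cone of the left-right action. By Derksen–Makam [DM, Theorem 1.8], for every $q\ge n$ there are then $q\times q$ matrices $Y_i$ with $\sum c_i\otimes Y_i$ invertible. Call such a tuple a *witness*.

**Part 1.** Perturb a witness so that all $Y_i$ are invertible, and put $V_i=Y_iY_0^{-1}$. Direct sums of two such tuples, of sizes $n$ and $n+1$, cover all large $N$. They have $V^{\pm1}$ and $L(V)^{-1}$ bounded. Apply Lemma 2.2 and Proposition 5.1.

**Part 2.** Tensor witnesses of sizes $n+1$ and $n+2$ with the diagonal matrices of square roots and of cube roots of unity. This gives four traceless witnesses whose sizes are at least $4$ and have greatest common divisor $1$. Their direct sums give, for all large $N$, a bounded tuple $Y$ with $(\sum c_i\otimes Y_i)^{-1}$ bounded.

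Every traceless matrix is a sum of rank-one matrices of square zero. Hence each $Y_i$ is a sum of a fixed number $m$ of bounded matrices $Z$ with $Z^2=0$ and $\operatorname{rank}Z\le N/4$.

Realize the GUE matrices, independently for different $N$, as
$$G_i=(2m)^{-1/2}\sum_{j=1}^{2m}U_{ij}\Lambda_{ij}U_{ij}^*,$$
where the $\Lambda_{ij}$ are independent ordered GUE spectra. Almost sure convergence in this coupling implies it in every coupling, by the two Borel–Cantelli lemmas.

Condition on the $\Lambda_{ij}$. By Wigner's theorem and convergence of the extreme eigenvalues, almost surely $\|\Lambda_{ij}-\Lambda\|\to0$, where $\Lambda$ is the diagonal matrix of symmetric semicircle quantiles. For some $c>0$, $\Lambda$ has at least $N/4$ eigenvalues above $c$ and as many below $-c$.

For each $Z$, the ranges of $Z$ and $Z^*$ are orthogonal. Choose a unitary conjugate $\Lambda'$ of $\Lambda$ that leaves both invariant, is at least $c$ on the first, and is at most $-c$ on the second. Then
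$$S=-\int_0^\infty e^{-x\Lambda'}Ze^{x\Lambda'}\,dx$$
is bounded, $S^2=0$, and $(I+S)\Lambda'(I+S)^{-1}=\Lambda'+Z$.

Since $-\Lambda'$ is also a unitary conjugate of $\Lambda$, each $Z$ is a sum of two conjugates of $\Lambda$ by bounded matrices with bounded inverses. Substituting these conjugating matrices for the $U_{ij}$ turns $G_i$ into $(2m)^{-1/2}Y_i+o(1)$ in norm. The resulting evaluation of $\sum c_i\otimes G_i$ has a bounded inverse, and Proposition 5.1 applies. ∎

## References

[AGZ] G. Anderson, A. Guionnet, O. Zeitouni, *An Introduction to Random Matrices*, Cambridge University Press, 2010.

[Am] S. A. Amitsur, Generalized polynomial identities and pivotal monomials, *Trans. Amer. Math. Soc.* 114 (1965).

[BD] A. Basak, A. Dembo, Limiting spectral distribution of sums of unitary and orthogonal matrices, *Electron. Commun. Probab.* 18 (2013).

[BSS] S. Belinschi, P. Śniady, R. Speicher, Eigenvalues of non-Hermitian random matrices and Brown measure of non-normal operators: Hermitian reduction and linearization method, arXiv:1506.02017.

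[Br] L. G. Brown, Lidskii's theorem in the type II case, in *Geometric Methods in Operator Algebras (Kyoto, 1983)*, 1986.

[CW] A. Carbery, J. Wright, Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$, *Math. Res. Lett.* 8 (2001).

[CKMYZ] B. Collins, Y. Kitagawa, A. Miyagawa, W. Yuan, P. Zhong, Brown measures and spectral convergence for arbitrary GUE polynomials, arXiv:2611.12785.

[CGH] N. Cook, A. Guionnet, J. Husson, Spectrum and pseudospectrum for quadratic polynomials in Ginibre matrices, arXiv:2008.08833.

[DM] H. Derksen, V. Makam, Polynomial degree bounds for matrix semi-invariants, *Adv. Math.* 310 (2017).

[DHH+] B. Driver, B. Hall, C.-W. Ho, T. Kemp, Y. Nemish, E. Nikitopoulos, F. Parraud, Matrix random walks and the Lima Bean law, arXiv:2510.10712.

[GKZ] A. Guionnet, M. Krishnapur, O. Zeitouni, The single ring theorem, *Ann. of Math.* 174 (2011).

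[H1] Y. Han, Brown measure convergence for the spectrum of polynomials in Ginibre matrices, arXiv:2606.01664.

[H2] Y. Han, Universality of Brown measure convergence for non-Gaussian matrix polynomials with adjoints, arXiv:2611.20657.

[HZ] C.-W. Ho, P. Zhong, Deformed single ring theorems, arXiv:2210.11147.

[MS] T. Mai, R. Speicher, Fuglede–Kadison determinants of matrix-valued semicircular elements, preprint, 2024.

[PR] D. Petz, J. Réffy, Large deviation for the empirical eigenvalue density of truncated Haar unitary matrices, *Probab. Theory Related Fields* 133 (2005).

[RV] M. Rudelson, R. Vershynin, Invertibility of random matrices: unitary and orthogonal perturbations, *J. Amer. Math. Soc.* 27 (2014).

[Ru] W. Rudin, *Function Theory in the Unit Ball of $\mathbb C^n$*, Springer, 1980.

[Sn] P. Śniady, Random regularization of Brown spectral measure, *J. Funct. Anal.* 193 (2002).

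[Vo] D. Voiculescu, Limit laws for random matrices and free products, *Invent. Math.* 104 (1991).

[Zh] M. S. Zhou, Convergence of the laws of non-Hermitian sums of projections, arXiv:2411.17159.
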